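\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{booktabs}
\usepackage{microtype}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Sph}{\mathbb S}
\newcommand{\F}{\mathbb F_p}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\unitrel}{\mathrel{\doteq}}

\title[Differentials on the divided $\beta$-family]
{Nonpermanent divided $\beta$-elements\\ in the stable stems at odd primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The divided $\beta$-elements generate the $2$-line of the Adams--Novikov
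spectral sequence of the sphere at an odd prime $p$. We compute the first
possible differential on $\beta_{sp^n/j}$ as the product of an
$\alpha$-element and a $p$th power. We show that it is nonzero for
$2\leq s\leq p-1$, large $n$, and an explicit range of denominators
$j>p^n$. Consequently the $2$-line supports differentials in a set of stems
of positive lower density. For $p\geq5$ all these elements survive
$K(2)$-locally, and the previously known differentials on this line were
those of Toda and Ravenel on the Kervaire classes. The targets are detected
by an action of the additive group on a formal group over a polynomial ring
in two variables.
\end{abstract}

\maketitle

\section{Introduction}

Wan \cite{Wan} recently answered a question of Carrick and Davies
\cite{CD} by proving that the $3$-primary class $x_{153,3}$, which was
reported to survive $K(2)$-locally, also survives in the sphere. Behind that
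question lies a general one: which $v_2$-periodic classes of the
Adams--Novikov spectral sequence come from stable homotopy? The basic case
is the $2$-line, computed by Miller, Ravenel, and Wilson \cite{MRW}. For
$p\geq5$ the $K(2)$-local spectral sequence collapses, so it places no
restriction on the answer. We prove that nevertheless, at every odd prime,
a positive constant times $N$ of the generators of the $2$-line in stems
at most $N$ support a nonzero differential, for all large $N$.

Throughout, $p$ is an odd prime, $q=2p-2$, and spectra are $p$-local. Let
$\Sph$ be the sphere and $M=\Sph/p$ the Moore spectrum. For $j\geq1$ let
$M_j$ be the cofiber of the $j$th iterate of the Adams map
$v_1\colon\Sigma^qM\to M$. We write $\unitrel$ for equality up to a unit
of $\mathbb Z_{(p)}$.

The Adams--Novikov spectral sequence of a spectrum $Y$ begins with
\[
E_2^{f,t}(Y)=\Ext^{f,t}_{\BP_*\BP}(\BP_*,\BP_*Y).
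\]
The integer $f$ is the filtration and $t-f$ is the stem. For $\Sph$, $M$,
and $M_j$ these groups vanish unless $q$ divides $t$, so the first possible
differential is $d_{2p-1}$. Put $H^f=E_2^{f,*}(M)$. The comodule
sequences for division by $v_1$ and by $p$ give connecting maps
\[
\Ext^0\bigl(\BP_*,\BP_*/(p,v_1^\infty)\bigr)\xrightarrow{\partial_1}H^1,
\qquad
H^f\xrightarrow{\partial_0}E_2^{f+1,*}(\Sph).
\]
By the geometric boundary theorem \cite[Theorem~2.3.4]{Rav}, the map
$\partial_0$ commutes with differentials up to sign. As usual
$\alpha_i=\partial_0(v_1^i)$.

We recall the divided $\beta$-elements from \cite[\S\S2 and~5]{MRW}. Set
$a_0=1$ and $a_n=p^n+p^{n-1}-1$ for $n\geq1$. In $v_2^{-1}\BP_*$ define
$x_0=v_2$, $x_1=v_2^p-v_1^pv_2^{-1}v_3$, and
\begin{equation}\label{eq:xn}
\begin{aligned}
x_2&=x_1^p-v_1^{p^2-1}v_2^{p^2-p+1}-v_1^{p^2+p-1}v_2^{p^2-2p}v_3,\\
x_n&=x_{n-1}^p-2v_1^{a_n-p}v_2^{p^n-p^{n-1}+1}\qquad(n\geq3).
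\end{aligned}
\end{equation}
Let $s\geq1$ be prime to $p$ and let $1\leq j\leq a_n$, with $j\leq p^n$
if $s=1$. Then $x_n^s/v_1^j$ is a primitive of $\BP_*/(p,v_1^\infty)$, and
we put
\[
y_{sp^n/j}=\partial_1(x_n^s/v_1^j),\qquad
\beta_{sp^n/j}=\partial_0(y_{sp^n/j}).
\]
The class $\beta_{sp^n/j}$ has order $p$, filtration two, and stem
$(sp^n(p+1)-j)q-2$. These classes and their divisors by powers of $p$
generate the $2$-line \cite[Theorem~2.6]{MRW}.

Most results about their fate are positive. For $p\geq5$, Smith
\cite{Smith} proved that the classes with $j=1$ survive. Oka
\cite{OkaI,OkaII,OkaSmall} extended this to $j\leq2^{n-1}p$ for $s\geq2$
and $n\geq1$. Shimomura \cite{Shi10} and Hong and Wang \cite{HW} reached
$j\leq p^2-1$ for $n=2$. At the prime three, families of survivors come
from the self-maps of Behrens and Pemmaraju \cite{BP} and of Belmont and
Shimomura \cite{BS}.

In the other direction, Toda \cite{Toda67,Toda68} found the differential
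$d_{2p-1}(\beta_{p/p})\unitrel\alpha_1\beta_1^p$. Ravenel \cite{Rav78}
deduced that no Kervaire class $\beta_{p^n/p^n}$ with $n\geq1$ survives.
At $p=3$ there are further differentials, which are visible
$K(2)$-locally \cite{Shi97}. For $p\geq5$ we know of no other differential
on the $2$-line that has been established. The introduction of \cite{HW}
lists only elements with $j\leq p^n$ as candidates for survival, but gives
no differential on the others. The Kervaire classes occupy only
$O(\log N)$ of the first $N$ stems.

Our first theorem extends the Toda--Ravenel differential to the whole
family, apart from small $n$ and the $p$ largest denominators.

\begin{theorem}\label{thm:formula}
Suppose that $\beta_{sp^n/j}$ is defined, with $n\geq3$ and
$j\leq a_n-p$. Write $j=pj'-i$ with $0\leq i<p$. Then
\[
d_{2p-1}(\beta_{sp^n/j})\unitrel\alpha_{i+1}\,\beta_{sp^{n-1}/j'}^{\,p}.
\]
\end{theorem}

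If $j\equiv1\pmod p$ the right side vanishes, because $\alpha_p$ is
divisible by $p$. The main difficulty is to prove that it is nonzero in
other cases. It has filtration $2p+1$, so it is zero $K(2)$-locally when
$p\geq5$.

\begin{samepage}
\begin{theorem}\label{thm:main}
Let $2\leq s\leq p-1$ and $n\geq3$, and assume $n\geq5$ if $s=p-1$. Let
$J$ be the least integer greater than
\[
p^n+1+\frac{sp^n}{p^2-p+1}.
\]
Then $J\leq a_n-p$, and the following hold for $J\leq j\leq a_n$.
\begin{enumerate}
\item[(a)] The class $y_{sp^n/j}$ supports a nonzero $d_{2p-1}$ in the
spectral sequence of $M$.
\item[(b)] If $j\not\equiv1\pmod p$, then $\beta_{sp^n/j}$ supports a
nonzero $d_{2p-1}$ in the spectral sequence of $\Sph$.
\item[(c)] If $j\geq J+a_{n-2}$, then no self-map of $M_j$ of degree
$sp^n(p+1)q$ induces an isomorphism in $K(2)$-homology.
\end{enumerate}
In particular, the stems in which $d_{2p-1}$ is nonzero on the $2$-line
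of the sphere form a set of positive lower density.
\end{theorem}
\end{samepage}

Table~\ref{tab:examples} lists some of these ranges. For example,
$d_9(\beta_{250/144})\unitrel\alpha_2\beta_{50/29}^5\neq0$ at $p=5$.

\begin{table}[ht]
\centering
\caption{Ranges of denominators in Theorem~\ref{thm:main}. Part (b)
omits those congruent to $1$ modulo $p$.}
\label{tab:examples}
\begin{tabular}{cccc}
\toprule
$p$ & $n$ & $s$ & Range of $j$\\
\midrule
$3$ & $5$ & $2$ & $314\leq j\leq323$\\
$5$ & $3$ & $2$ & $138\leq j\leq149$\\
$5$ & $3$ & $3$ & $144\leq j\leq149$\\
$5$ & $4$ & $2$ & $686\leq j\leq749$\\
$7$ & $3$ & $2$ & $360\leq j\leq391$\\
\bottomrule
\end{tabular}
\end{table}

These theorems do not classify the survivors. Our detection says nothing
when $s>p$ or $j\leq p^n$. In particular, Theorem~\ref{thm:formula} gives
$d_{2p-1}(\beta_{p^n/p^n-1})\unitrel\alpha_2\beta_{p^{n-1}/p^{n-1}}^p$
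for $n\geq3$, but we cannot decide whether this product vanishes. We
therefore do not settle the survival of the corresponding Adams classes
$h_0h_{n+1}$.

Section~\ref{sec:classes} records the relations we need on $E_2$.
Section~\ref{sec:differential} proves Theorem~\ref{thm:formula} with
extended powers. This is the method of Toda \cite{Toda68}, developed for
Adams-type spectral sequences by Bruner \cite[Chapters~IV--VI]{BMMS}. We
give a direct argument because the input is a class on the Moore spectrum
that need not survive. Sections~\ref{sec:group} and~\ref{sec:detect}
construct the detector. The idea of restricting to a group that acts on a
formal group is Ravenel's \cite{Rav78}, and Hill, Hopkins, and Ravenel
\cite{HHR} combined it with valuations. They use finite groups. We use the
additive group scheme, acting nontrivially on the base, which allows large
powers of $v_1$ to remain visible. Section~\ref{sec:proof} proves
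Theorem~\ref{thm:main}.

\section{The relevant \texorpdfstring{$E_2$}{E2}-classes}
\label{sec:classes}

The ring $H^*$ is the cohomology of the cosimplicial commutative
$\F$-algebra $\pi_*(\BP^{\wedge(\bullet+1)})/p$. The $p$th power map of
this algebra induces a ring endomorphism $\varphi$ of $H^*$ that preserves
filtration. It satisfies
\begin{equation}\label{eq:frobenius}
\varphi\,\partial_1(x/v_1^j)=\partial_1(x^p/v_1^{pj}).
\end{equation}
Let $\delta\colon H^f\to H^{f+1}$ be the reduction of $\partial_0$ modulo
$p$. It is a derivation with $\delta^2=0$. The class $h_0=\delta(v_1)$ is
represented by $t_1$.

For a $1$-cocycle $y$ in a cosimplicial commutative $\F$-algebra, set
\[
w(y)=\sum_{l=1}^{p-1}\frac1p\binom pl\,(d^0y)^l(d^2y)^{p-l}.
\]
If $\tilde y$ is an integral lift of a cocycle representing $y\in H^1$,
then $d^1\tilde y\equiv d^0\tilde y+d^2\tilde y$ modulo $p$. The $p$th
powers of the two sides agree modulo $p^2$, which shows that
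\begin{equation}\label{eq:witt}
\delta\varphi(y)\ \text{ is represented by }\ -w(y).
\end{equation}

\begin{lemma}\label{lem:relations}
The following relations hold whenever the classes on the left are defined.
\begin{enumerate}
\item[(a)] If $n\geq3$ and $j=pj'-i\leq a_n-p$ with $0\leq i<p$, then
\[
y_{sp^n/j}=v_1^i\,\varphi(y_{sp^{n-1}/j'}).
\]
\item[(b)] If $k\geq2$ and $j'\geq p^k$, then
\[
v_1^{\,j'-p^k+p^{k-2}}\,y_{sp^k/j'}=v_1^{\,p^{k-2}}\,\varphi^k(y_{s/1}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) we have $j'\leq a_{n-1}$, since $a_n-p=pa_{n-1}-1$, and
$j'\leq p^{n-1}$ if $s=1$. So the right side is defined. By
\eqref{eq:xn}, $x_n\equiv x_{n-1}^p$ modulo $v_1^j$, and
\eqref{eq:frobenius} gives the relation. Induction on \eqref{eq:xn} shows
that $x_k\equiv v_2^{p^k}$ modulo $(p,v_1^{p^k-p^{k-2}})$ for $k\geq2$.
Hence both sides of (b) equal
$\partial_1(v_2^{sp^k}/v_1^{p^k-p^{k-2}})$.
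\end{proof}

\section{The differential}\label{sec:differential}

Theorem~\ref{thm:formula} follows from a formula on the Moore spectrum.

\begin{proposition}\label{prop:toda}
For every homogeneous $y\in H^1$ we have
\[
d_{2p-1}(\varphi y)\unitrel v_1\,(\delta y)^p
\]
in the Adams--Novikov spectral sequence of $M$.
\end{proposition}

\subsection{The filtered sphere}

For an integer $T$ put
\[
\mathcal S^T=\operatorname{Tot}\,\tau_{\geq Tq}\,
\MU_{(p)}^{\wedge(\bullet+1)}.
\]
These spectra form a decreasingly filtered $\mathbb E_\infty$-ring
$\mathcal S$. It is the filtered sphere of \cite[\S3]{GIKR}, reindexed by
sparseness. We have
\[
\pi_{Tq-f}\gr^T\mathcal S=E_2^{f,Tq}(\Sph),\qquad
\pi_{Tq-f}\gr^T(\mathcal S\wedge M)=E_2^{f,Tq}(M).
\]
For any filtered spectrum, let $\mathbf d$ denote the map on homotopy
induced by the boundary $\gr^T\to\Sigma\gr^{T+1}$. For $\mathcal S$ and
$\mathcal S\wedge M$ it is $\pm d_{2p-1}$.

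The spectrum $\gr^0(\mathcal S\wedge M)$ is $H\F$. The homotopy of
$\gr^1(\mathcal S\wedge M)$ has basis $h_0$ and $v_1$, in degrees $q-1$
and $q$. The quotients of $\mathcal S^0$ and $\mathcal S^0\wedge M$ by
their second filtration stages are the Postnikov sections
$\tau_{\leq q-1}\Sph$ and $\tau_{\leq q}M$. In both of them the
$k$-invariant that attaches $\pi_{q-1}$ is a unit multiple of the Steenrod
operation $P^1$.

Up to even suspensions, the graded $\mathbb E_\infty$-$\F$-algebra
$\gr(\mathcal S\wedge M)$ is the totalization of the cosimplicial ring
$\pi_*(\MU^{\wedge(\bullet+1)})/p$. For $y\in H^1$ of internal degree
$Nq$, its lowest Dyer--Lashof operation $Q=Q^{Nq/2}$ is therefore a unit
multiple of the Steenrod operation $P^0$ of that cosimplicial ring
\cite{May}. We have
\begin{equation}\label{eq:Q}
Qy\unitrel\varphi y.
\end{equation}
Indeed, the universal $1$-cocycle is the coordinate $\sigma$ in the cobar
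complex of the additive group. The class $P^0\sigma$ has polynomial degree
$p$, so it is a multiple of $\sigma^p$. Restriction to the subgroup
$\mathbb Z/p$, on whose cohomology $P^0$ is the identity, shows that the
multiple is nonzero.

\subsection{The universal example}

Let $y\in H^1$ have internal degree $Nq$, and let $Z=\Sigma^{Nq-2}M$. The
mod-$p$ homology of $Z$ has a generator $a$ in degree $Nq-1$ and its
Bockstein $a'$ in degree $Nq-2$. By duality, $y$ is a map
$Z\to\gr^N\mathcal S$. After extending scalars to $\F$, this map sends $a$
to $\pm y$ and $a'$ to $\pm\delta y$.

Write $D_p$ for the $p$th extended power, and put $b=p(Nq-2)$. The groups
$H_b(D_pZ;\F)$ and $H_{b+1}(D_pZ;\F)$ are spanned by $(a')^p$ and
$(a')^{p-1}a$. The class $Qa$ has degree $b+q+1$. If
$\mathrm{Bock}$ denotes the homology Bockstein, then the Nishida relations
\cite[Theorem~I.1.1]{CLM} give
\begin{equation}\label{eq:nishida}
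P^1_*(Qa)=0,\qquad P^1_*(\mathrm{Bock}\,Qa)\unitrel(a')^p.
\end{equation}

\begin{lemma}\label{lem:universal}
In the filtered spectrum $\mathcal S\wedge M\wedge D_pZ$ we have
\[
\mathbf d(Qa)\unitrel v_1\otimes(a')^p.
\]
\end{lemma}

\begin{proof}
For degree reasons,
\[
\mathbf d(Qa)=\kappa\,v_1\otimes(a')^p+\kappa'\,h_0\otimes(a')^{p-1}a
\]
with $\kappa,\kappa'\in\F$. Projection to $\tau_{\leq q-1}M$ shows that
the second term is a multiple of $h_0\otimes P^1_*(Qa)$. Thus $\kappa'=0$
by \eqref{eq:nishida}.

The top-cell map $M\to\Sigma\Sph$ carries $Qa$ to the integral Bockstein
of $Qa$. In $\mathcal S\wedge D_pZ$, the operator $\mathbf d$ sends that
class to a unit multiple of $\alpha_1\otimes P^1_*(\mathrm{Bock}\,Qa)$.
This is nonzero by \eqref{eq:nishida}. Naturality gives
$\mathbf d(Qa)\neq0$, so $\kappa\neq0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:toda}]
Let $Z(N)$ be the filtered spectrum that equals $Z$ in stages at most $N$
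and is zero in higher stages. Let $\mathcal Z$ be the fiber of the natural
map $Z(N)\to Z(N+1)$. Its only nonzero graded pieces are
$\gr^N\mathcal Z=Z$ and $\gr^{N+1}\mathcal Z=\Sigma^{-1}Z$. A filtered map
$\mathcal Z\to\mathcal S$ is the same as a map $Z\to\gr^N\mathcal S$, so
$y$ defines one whether or not it survives.

The $\mathbb E_\infty$-structure of $\mathcal S$ and the projection
$\mathcal Z\to Z(N)$ give maps of filtered spectra
\begin{equation}\label{eq:span}
\mathcal S\wedge M\longleftarrow
\mathcal S\wedge M\wedge D_p\mathcal Z\longrightarrow
\mathcal S\wedge M\wedge(D_pZ)(pN).
\end{equation}
Passage to the associated graded commutes with $D_p$. The first two graded
pieces of $D_p\mathcal Z$ are therefore
\[
\gr^{pN}D_p\mathcal Z=D_pZ,\qquad
\gr^{pN+1}D_p\mathcal Z=(Z^{\wedge(p-1)})_{h\Sigma_{p-1}}\wedge\Sigma^{-1}Z.
\]
Since $a$ has odd degree, the homology of
$(Z^{\wedge(p-1)})_{h\Sigma_{p-1}}$ is spanned by $(a')^{p-1}$ and
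$(a')^{p-2}a$. The homology of the second graded piece thus vanishes above
degree $b+1$.

It follows that the right map in \eqref{eq:span} is an equivalence on
$\gr^{pN}$ and an isomorphism on $\pi_{b+q}\gr^{pN+1}$.
Lemma~\ref{lem:universal} therefore holds in the middle term. The left map
sends $Qa$ to $\pm Qy$ and $v_1\otimes(a')^p$ to $\pm v_1(\delta y)^p$. Now
apply \eqref{eq:Q}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Put $y=y_{sp^{n-1}/j'}$. Multiplication by $v_1$ commutes with
differentials because it is induced by the Adams map.
Lemma~\ref{lem:relations}(a) and Proposition~\ref{prop:toda} give
\[
d_{2p-1}(y_{sp^n/j})\unitrel v_1^{i+1}(\delta y)^p.
\]
The class $\delta y$ is the reduction of $\beta_{sp^{n-1}/j'}$, and
$\partial_0$ is linear over $E_2(\Sph)$. Applying $\partial_0$ proves the
formula.
\end{proof}

\section{An additive group acting on a formal group}\label{sec:group}

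Set $r=p^2-p+1$ and
\[
R=\F[\varpi,\varpi^pz]\subset\F[\varpi,z].
\]
Thus $R$ is spanned by the monomials $\varpi^\nu z^m$ with $\nu\geq pm$.
The additive group $\Ga$, with coordinate $\sigma$, acts on $R$ by fixing
$\varpi$ and sending $z$ to $z+\sigma$. The action is encoded by a Hopf
algebroid $(R,R[\sigma])$. The notation $O(\varpi^\nu)$ always refers to
divisibility in the polynomial ring on $\varpi$, $z$, and the group
coordinates.

\begin{proposition}\label{prop:group}
There is a map of ungraded Hopf algebroids
\[
(\BP_*/p,\ \BP_*\BP/p)\longrightarrow(R,R[\sigma])
\]
with $v_1\mapsto-\varpi^r$, $v_2\mapsto\varpi+O(\varpi^2)$, and
$t_1\mapsto\varpi\sigma$.
\end{proposition}

\begin{proof}
Let $G$ be the $p$-typical formal group law over $\F[\varpi]$ with
\[
[p]_G(x)=(-\varpi^rx^p)+_G\varpi x^{p^2}.
\]
Over $\F[\varpi,z]$ consider the $p$-typical curve
\[
\gamma_z(x)=x+_G\sum_{i\geq1}{}^{G}\,\varpi z^{p^{i-1}}x^{p^i}.
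\]
It is a strict isomorphism $G_z\to G$ for a unique $p$-typical law $G_z$.
The isomorphisms $\gamma_z^{-1}\gamma_{z+\sigma}\colon G_{z+\sigma}\to G_z$
satisfy the cocycle condition. They define a map of Hopf algebroids to
$(\F[\varpi,z],\F[\varpi,z,\sigma])$. The stated images of $v_1$, $v_2$,
and $t_1$ follow from the definition of $\gamma_z$ and the congruence
\begin{equation}\label{eq:etaR}
\eta_R(v_2)\equiv v_2+v_1t_1^p-v_1^pt_1\pmod p.
\end{equation}
It remains to prove that the images of all $v_i$ and $t_i$ lie in
$R[\sigma]$.

We use Cartier's operators on curves \cite{Zink}. Let $B$ and $B_0\subset B$
be the perfections of $\F[\varpi,z,\sigma]$ and $R[\sigma]$. Comparing
monomials gives $B_0\cap\F[\varpi,z,\sigma]=R[\sigma]$, so it is enough to
land in $B_0$. The ring $\mathbb E$ of series $\sum_{i\geq0}V^ic_i$ with
$c_i\in W(B)$ acts on the $p$-typical curves of $G$ over $B$. Here
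$(V\gamma)(x)=\gamma(x^p)$, a Teichm\"uller element acts by
$([c]\gamma)(x)=\gamma(cx)$, and $[c]V=V[c^p]$. The images of $v_i$ and
$t_i$ are the unique coefficients in the expansions
\begin{equation}\label{eq:expansions}
p\gamma_z=\sum_{i\geq1}V^i[v_i]\gamma_z,\qquad
\gamma_{z+\sigma}-\gamma_z=\sum_{i\geq1}V^i[t_i]\gamma_z.
\end{equation}

Let $\mathcal J\subset\mathbb E$ consist of the series
$\sum_{i\geq1}V^ic_i$ with $c_i\in[\varpi]W(B_0)$. It is closed under left
multiplication by any series with coefficients in $W(B_0)$. Put
\[
g=\sum_{i\geq1}V^i[\varpi],\qquad v=-V[\varpi^r]+V^2[\varpi],
\qquad Y=z^{1/p}.
\]
Then $g,v\in\mathcal J$ and $\varpi Y\in B_0$. For the identity curve
$\gamma(x)=x$ we have
\[
p\gamma=v\gamma,\qquad \gamma_z=(1+[Y]g)\gamma.
\]
Since $p+r=p^2+1$, the product $gv$ telescopes:
\begin{equation}\label{eq:telescope}
gv=\sum_{i\geq1}(V^{i+2}-V^{i+1})[\varpi^{p^2+1}]
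   =-[\varpi]V^2[\varpi].
\end{equation}

For $h\in\mathcal J$ the series $h[Y]$ has coefficients in $W(B_0)$. Hence
$h[Y]g$ lies in $\mathcal J$ and has larger $V$-adic order than $h$. Right
multiplication by $1+[Y]g$ is therefore a bijection of $\mathcal J$, and
\begin{equation}\label{eq:same-lattice}
\mathcal J\gamma_z=\mathcal J\gamma.
\end{equation}

We claim that both left sides in \eqref{eq:expansions} belong to this
group. By \eqref{eq:telescope},
\[
p\gamma_z=v\gamma+[Y]gv\gamma=\bigl(v-[\varpi Y]V^2[\varpi]\bigr)\gamma
\in\mathcal J\gamma.
\]
For the second, write $[Y+\sigma^{1/p}]=[Y]+[\sigma^{1/p}]+pc$ with
$c\in W(B)$. After multiplication by $[\varpi]$ the three Teichm\"uller
elements lie in $W(B_0)$, and their signed sum reduces to zero in $B_0$.
Since $B_0$ is perfect and $W(B)$ has no $p$-torsion, this gives
$c[\varpi]\in W(B_0)$. Using \eqref{eq:telescope} again,
\[
\gamma_{z+\sigma}-\gamma_z
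=\bigl([\sigma^{1/p}]g-c[\varpi]V^2[\varpi]\bigr)\gamma
\in\mathcal J\gamma.
\]

Finally, every element of $\mathcal J\gamma_z$ has an expansion
$\sum_{i\geq1}V^i[e_i]\gamma_z$ with $e_i\in B_0$. To see this, write
$p\gamma_z=h'\gamma_z$ with $h'\in\mathcal J$. If $h\in\mathcal J$ begins
with $V^ic_i$, write $c_i=[e_i]+pc_i'$ with $e_i\in B_0$ and
$c_i'\in W(B_0)$. The term $V^ic_i'p\gamma_z$ equals $V^ic_i'h'\gamma_z$.
Thus $h\gamma_z-V^i[e_i]\gamma_z$ is obtained by applying to $\gamma_z$ an
element of $\mathcal J$ of order greater than $i$. Iterating gives the
expansion. Uniqueness in \eqref{eq:expansions} now shows that all
$v_i$ and $t_i$ lie in $B_0$.
\end{proof}

Proposition~\ref{prop:group} gives a ring map
\[
\Phi\colon H^*\longrightarrow H^*(\Ga;R).
\]
To detect multiples of $h_0$ we enlarge the group. The strict automorphism
$[1+p]$ of $G_z$ is defined over $R$ and commutes with all isomorphisms.
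Letting a generator of $\mathbb Z$ act trivially on $R$ and by $[1+p]$ on
$G_z$ extends the action to $\Ga\times\mathbb Z$. The cohomology of this
product is $H^*(\Ga;R)\otimes\Lambda(\zeta)$, where $\zeta$ generates
$H^1(\mathbb Z;\F)$. So $\Phi$ extends to a ring map $\Phi+\zeta\Phi'$,
where $\Phi'$ lowers cohomological degree by one.

The value of $t_1$ on $[1+p]$ is $v_1$. If $\lambda_0$ is the class of the
cocycle $\sigma$, we obtain
\begin{equation}\label{eq:h0}
\Phi(h_0)=\varpi\lambda_0,\qquad
\Phi'(h_0u)=\Phi(v_1u)-\varpi\lambda_0\Phi'(u)\quad\text{for }u\in H^*.
\end{equation}
Both $\Phi$ and $\Phi'$ turn multiplication by $v_1$ into multiplication
by $-\varpi^r$.

\section{Detection of the targets}\label{sec:detect}

Let $P_m\subset\F[z]$ be the representation of $\Ga$ on polynomials of
degree at most $m$. Sorting monomials by their power of $\varpi$ gives
\begin{equation}\label{eq:rees}
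H^*(\Ga;R)=\bigoplus_{\nu\geq0}\varpi^\nu\,
H^*(\Ga;P_{\lfloor\nu/p\rfloor}).
\end{equation}
Multiplication by $\varpi$ is induced by the inclusions among the $P_m$.
Recall that
\[
H^*(\Ga;\F)=\Lambda(\lambda_0,\lambda_1,\ldots)\otimes\F[\mu_0,\mu_1,\ldots],
\]
where $\lambda_i$ and $\mu_i$ are represented by $\sigma^{p^i}$ and
$w(\sigma^{p^i})$. We keep these names for their images under the
inclusion of constants $\F\to P_m$.

\subsection{The coefficient functionals}

For $k\geq0$ put $m_k=(p-1)p^k-1$. By Lucas's theorem, the coalgebra
$\F[\sigma]$ is the tensor product of the subcoalgebras
\[
C_i=\F\{\sigma^{lp^i}:0\leq l\leq p-1\},\qquad i\geq0.
\]
Each $C_i$ is dual to $\F[u]/u^p$, and its cohomology is
$\Lambda(\lambda_i)\otimes\F[\mu_i]$. With respect to this decomposition,
\[
P_{m_k}=C_0\otimes\cdots\otimes C_{k-1}\otimes C_k',
\]
where $C_k'\subset C_k$ is given by $l\leq p-2$. The first $k$ factors are
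injective. The K\"unneth theorem gives an isomorphism of
$H^*(\Ga;\F)$-modules
\begin{equation}\label{eq:kunneth}
H^*(\Ga;P_{m_k})\cong H^*(C_k;C_k')\otimes
\Lambda(\lambda_{k+1},\ldots)\otimes\F[\mu_{k+1},\ldots].
\end{equation}

The comodule $C_k'$ is a Jordan block of size $p-1$. The periodic
resolution for $\F[u]/u^p$ shows that $H^*(C_k;C_k')$ has dimension one in
every nonnegative degree. In degree $2f$ it is spanned by the image of
$\mu_k^f$. The image of $\lambda_k$ is zero, since it is the coboundary of
$z^{p^k}$. We write $\eta_k$ for a generator in degree one. The classes
$\lambda_i$ and $\mu_i$ with $i<k$ act as zero on \eqref{eq:kunneth}.

Fix $k\geq2$ and set $L=(p-1)p^{k+1}$. If $\nu<L$, then
$\lfloor\nu/p\rfloor\leq m_k$. Map the corresponding summand of
\eqref{eq:rees} to $H^*(\Ga;P_{m_k})$ and take the coefficient of
$\mu_k^f$ in \eqref{eq:kunneth}. Doing so for every $\nu<L$ defines
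$\F[\varpi]$-linear maps
\[
\ell_f\colon H^{2f}(\Ga;R)\longrightarrow\F[\varpi]/\varpi^L.
\]
They vanish on multiples of $\lambda_0$. For a nonzero element of the
target, $\ord$ denotes the least exponent of $\varpi$ that occurs.

\begin{lemma}\label{lem:power}
For $u\in H^2(\Ga;R)$ we have $\ell_p(u^p)=\ell_1(u)^p$.
\end{lemma}

\begin{proof}
The $p$th power is additive on classes of even degree. We may therefore
assume that $u=\varpi^\nu u_\nu$ lies in one summand of \eqref{eq:rees}.
Both sides vanish unless $p\nu<L$. In that case
$\lfloor\nu/p\rfloor\leq m_{k-1}$, and we may map $u_\nu$ to
$H^2(\Ga;P_{m_{k-1}})$. Since $pm_{k-1}\leq m_k$, its $p$th power can be
computed there and then mapped to $P_{m_k}$.

By \eqref{eq:kunneth} with $k-1$ in place of $k$, the image of $u_\nu$ has
the form
\[
\sum_{i\geq k-1}c_i\mu_i+\sum_{i\geq k}c_i'\,\eta_{k-1}\lambda_i
+\sum_{k\leq i<i'}c_{i,i'}\lambda_i\lambda_{i'}.
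\]
The class $\eta_{k-1}$ maps to zero in $H^1(\Ga;P_{m_k})$, because the
inclusion $C_{k-1}'\to C_{k-1}$ has injective target. The products
$\lambda_i\lambda_{i'}$ have no $\mu_k$-component. Hence
$\ell_1(u)=c_k\varpi^\nu$.

Each term in the last two sums has square zero. The $p$th power is thus
$\sum c_i\mu_i^p$, and $\ell_p(u^p)=c_k\varpi^{p\nu}$.
\end{proof}

\subsection{The divided \texorpdfstring{$\beta$}{beta}-elements}

\begin{lemma}\label{lem:order}
If $2\leq s\leq p-1$ and $p^k\leq j'\leq a_k$, then
$\ell_1\Phi(\delta y_{sp^k/j'})$ is nonzero, and
\[
\ord\ell_1\Phi(\delta y_{sp^k/j'})=(s+p-1)p^k-(j'-p^k)r.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:etaR}, the class $y_{s/1}$ is represented by
\[
\sum_{l=1}^s\binom sl v_1^{l-1}v_2^{s-l}(t_1^p-v_1^{p-1}t_1)^l.
\]
Proposition~\ref{prop:group} sends this cocycle to
$s\varpi^{s+p-1}\sigma^p+O(\varpi^{s+p})$. Apply $\varphi^{k-1}$ and then
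\eqref{eq:witt}. We find that $\Phi(\delta\varphi^ky_{s/1})$ is represented
by a cocycle whose lowest term in $\varpi$ is
\[
-s\,\varpi^{(s+p-1)p^k}\,w(\sigma^{p^k}).
\]
Consequently $\ell_1\Phi(v_1^{p^{k-2}}\delta\varphi^ky_{s/1})$ has order
\begin{equation}\label{eq:long-order}
p^{k-2}r+(s+p-1)p^k.
\end{equation}
Here we use that \eqref{eq:long-order} is less than $(2p-1)p^k$, which is
less than $L$.

Now apply $\delta$ to Lemma~\ref{lem:relations}(b). The terms obtained by
differentiating a power of $v_1$ are multiples of $h_0$, so $\ell_1\Phi$
kills them by \eqref{eq:h0}. It follows that
\[
\varpi^{(j'-p^k+p^{k-2})r}\,\ell_1\Phi(\delta y_{sp^k/j'})
\]
also has order \eqref{eq:long-order}. Subtracting the exponent of $\varpi$
gives the result.
\end{proof}

\section{Nonpermanence and self-maps}\label{sec:proof}

We prove Theorem~\ref{thm:main}. The inequality $J\leq a_n-p$ is
equivalent to $p^{n-1}-p-2>sp^n/r$, that is, to
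\[
p^{n-1}(r-sp)>(p+2)r=p^3+p^2-p+2.
\]
If $s\leq p-2$, the left side is at least $p^2(p+1)$. If $s=p-1$, it is
at least $p^4$. So the inequality holds in both cases.

\subsection{The Moore spectrum}

Take $k=n-1$ in Section~\ref{sec:detect}, so that $L=(p-1)p^n$. Write
$J=pj'-i$ with $0\leq i<p$. Then $p^k<j'\leq a_k$. Put
$\rho=\delta y_{sp^k/j'}$.

Let $J\leq j\leq a_n$, and set
\[
e=j-J,\qquad \Theta=d_{2p-1}(y_{sp^n/j})\in H^{2p}.
\]
We have $v_1^ey_{sp^n/j}=y_{sp^n/J}$. By Lemma~\ref{lem:relations}(a) and
Proposition~\ref{prop:toda}, there is a unit $\kappa$ with
\begin{equation}\label{eq:theta}
v_1^e\Theta=\kappa\,v_1^{i+1}\rho^p.
\end{equation}
Let $\omega=\ell_p\Phi(v_1^e\Theta)$. Lemma~\ref{lem:power} gives
$\omega\unitrel\varpi^{(i+1)r}\bigl(\ell_1\Phi(\rho)\bigr)^p$. By
Lemma~\ref{lem:order}, the lowest exponent in this expression is
\[
(i+1)r+(s+p-1)p^n-(pj'-p^n)r=L+sp^n-(J-p^n-1)r.
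\]
The definition of $J$ says exactly that this number is less than $L$.
Hence $\omega\neq0$. In particular $\Theta\neq0$, which proves (a).

\subsection{The sphere}

The reduction of $d_{2p-1}(\beta_{sp^n/j})$ modulo $p$ is
$\pm\delta\Theta$. Apply $\delta$ to \eqref{eq:theta}. Since
$\delta\rho=0$, we get
\[
v_1^e\,\delta\Theta+e\,h_0v_1^{e-1}\Theta=\kappa(i+1)\,h_0v_1^i\rho^p,
\]
where the second term on the left is absent if $e=0$. By \eqref{eq:h0},
$\ell_p\Phi'(h_0u)=\ell_p\Phi(v_1u)$ for every $u\in H^{2p}$. Applying
$\ell_p\Phi'$ to the last equation therefore gives
\[
\ell_p\Phi'(v_1^e\,\delta\Theta)=(i+1-e)\,\omega=(1-j)\,\omega.
\]
This is nonzero when $j\not\equiv1\pmod p$, and (b) follows.

For the density statement take $s=2$. As $n$ grows, the number of
denominators covered by (b) is asymptotic to
\[
\Bigl(1-\frac1p\Bigr)\Bigl(\frac1p-\frac2r\Bigr)p^n.
\]
The coefficient is positive because $r>2p$. These elements lie in distinct
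stems below $2p^n(p+1)q$. That bound grows by the fixed factor $p$ when $n$
increases by one, so the stems have positive lower density.

\subsection{Self-maps}

Suppose that $j\geq J+a_{n-2}$ and that $M_j$ has a self-map of degree
$sp^n(p+1)q$ inducing an isomorphism in $K(2)$-homology. On
$\BP_*M_j=\BP_*/(p,v_1^j)$ it is multiplication by a primitive $x$. The
primitives of $\BP_*/(p,v_1)$ form the ring $\F[v_2]$
\cite[Theorem~4.3.2]{Rav}, and $x$ is not nilpotent. Thus
$x\equiv c\,v_2^{sp^n}$ modulo $v_1$ for a unit $c$. The class $x$ is a
permanent cycle for $M_j$, so $\partial_1(x/v_1^j)$ is a permanent cycle
for $M$ by the geometric boundary theorem.

We use the following result of Miller, Ravenel, and Wilson
\cite[Theorem~5.3]{MRW}. The primitives of $v_2^{-1}\BP_*/(p,v_1^\infty)$
are the direct sum of $\F[v_1^{\pm1}]/\F[v_1]$ and the cyclic
$\F[v_1]$-modules generated by $x_{n'}^{s'}/v_1^{a_{n'}}$, for $n'\geq0$
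and integers $s'$ prime to $p$.

The primitive $(x-cx_n^s)/v_1^j$ has positive degree and is killed by
$v_1^{j-1}$. It is therefore a linear combination of elements
$x_{n'}^{s'}/v_1^{j''}$ with $j''<j$ and $j''\leq a_{n'}$. Comparing
degrees gives
\[
0<(p+1)(sp^n-s'p^{n'})=j-j''<(p+1)p^{n-1}.
\]
This forces $n'\leq n-2$. So the whole combination is killed by
$v_1^{a_{n-2}}$, and
\[
v_1^{a_{n-2}}\,\partial_1(x/v_1^j)=c\,y_{sp^n/(j-a_{n-2})}.
\]
The left side is a permanent cycle. The right side supports a nonzero
differential by (a), since $j-a_{n-2}\geq J$. This contradiction proves
(c) and finishes the proof of Theorem~\ref{thm:main}.

\end{document}
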